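\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\hh}{\mathfrak h}
\newcommand{\II}{\mathbb I}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\deco}{\tau_{\mathrm{deco}}}
\newcommand{\lcl}{\lambda_{\mathrm{cl}}}
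\newcommand{\cls}{c_{\mathrm{LS}}}

\title{A many-body H\"ormander theorem for quantum Markov semigroups\\ and sharp decoherence rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the decoherence of spin systems driven by a finite-range Hamiltonian and by local noise with self-adjoint Lindblad operators. The semigroup may be non-primitive, and the noise may be so degenerate that the Poincar\'e and logarithmic Sobolev inequalities fail. Under a local form of H\"ormander's bracket condition, we prove that the entropy produced during a bounded time controls the local relative entropies in all the directions generated by the brackets. The constant depends neither on the number $n$ of spins nor on a reference system. This has three consequences. First, if the brackets generate all single-site observables, the relative entropy decays at a size-independent rate, and the decoherence time in diamond norm is $O(\ln n)$. Second, for every finite-range Hamiltonian and dephasing of any strength, the decoherence rates are bounded below by those of the classical Markov chain given by Fermi's golden rule. Third, for dephased XXZ models on a box of side $L$, with arbitrary bounded anisotropy and disorder, the Liouvillian gap is of order $L^{-2}$ and the decoherence time is of order $L^2$ up to a factor $\ln L$. The main tool is a truncation of the Bogoliubov--Kubo--Mori metric which is monotone under channels and obeys a Leibniz rule.
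\end{abstract}

\section{Introduction}

A quantum Markov semigroup (QMS) with a faithful invariant state drives all observables into its decoherence-free algebra $\cN$, on which the evolution is unitary. The time this takes is the decoherence time. In order to estimate it, Bardet and Rouz\'e \cite{BR} extended hypercontractivity and the logarithmic Sobolev inequality to non-primitive QMS. For $n$ spins, such inequalities can replace the factor $n$ in the spectral gap estimate by $\ln n$. They also found an obstruction: when $\cN$ is non-trivial, the relative entropy to $\cN$ is not controlled by the Dirichlet form of $\sqrt\rho$. Replacing this form by the entropy production has led to an extensive theory of complete modified logarithmic Sobolev inequalities \cite{Bar,GR,GJLL}, recently pushed beyond GNS symmetry \cite{GG,GW}.

These inequalities compare a distance from equilibrium with an instantaneous dissipation. They therefore miss one of the most common models of decoherence,
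\begin{equation}\label{gen}
\frac{d\rho_t}{dt}=\cL(\rho_t),\qquad \cL(\rho)=-i[H,\rho]-\frac\gamma2\sum_a\,[L_a,[L_a,\rho]],
\end{equation}
in which the noise is degenerate and is spread by the Hamiltonian. Indeed, $H$ appears neither in the Dirichlet form nor in the entropy production. Under dephasing, where the $L_a$ are the Pauli matrices $Z_x$, both vanish on every diagonal state, however far it is from equilibrium.

The dephased XXZ chain of length $L$ is a standard test case. Its relaxation is expected to be diffusive, with a gap of order $L^{-2}$. This is supported by numerics and by perturbation theory at strong noise \cite{CB,Zni,BBJ}, and is known for the non-interacting chain \cite{MEP}. On the rigorous side, Fang, Lu and Tong \cite{FLT} and Li and Lu \cite{LL} adapted $\mathbb L_2$ hypocoercivity to Lindbladians, with applications to dephased spin models. Passing from $\mathbb L_2$ to the trace distance costs a factor $n$ in time. LaRacuente \cite{LaR} showed that, for a fixed unital QMS in finite dimension, exponential decay of the relative entropy can fail at early times but is recovered later. To our knowledge, no general method gave entropy decay for degenerate noise with constants independent of the size of an interacting system, and the $L^{-2}$ law had not been proved for interacting chains at arbitrary noise strength.

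\paragraph{Informal presentation:}
Let $\cP_t=e^{t\cL}$. The entropy production of \eqref{gen} is the sum of the squared norms of the commutators $[L_a,\rho]$ in the Bogoliubov--Kubo--Mori (BKM) metric at $\rho$. Fix a time $t$ and a local observable $K$, and consider the curve
\[
g(s)=\cP_{t-s}\big([K,\rho_s]\big),\qquad s\le t .
\]
By data processing, the size of $g(s)$ at $\rho_t$ is at most that of $[K,\rho_s]$ at $\rho_s$. The derivatives of $g$ involve only commutators of $[K,\cdot]$ with $\cL$. These are local, although $\cL$ is extensive. The first derivative contains the new direction $[H,K]$, and Taylor's formula bounds it by $g$ and a small multiple of $g''$. After summing over the lattice, the $g''$ term can be absorbed as soon as the brackets with $H$ close up locally. This follows the spirit of H\"ormander's theorem \cite{Hor} and of hypocoercivity \cite{Her,Vil}.

The difficulty is that $g'$ and $g''$ contain products of commutators with local operators, and multiplication is unbounded for the BKM metric. At $\rho=\mathrm{diag}(1-\varepsilon,\varepsilon)$, the squared norm of $\ket0\bra1$ is about $\ln(1/\varepsilon)$, while that of $\ket1\bra0\cdot\ket0\bra1$ is $1/\varepsilon$. The Dirichlet form of $\sqrt\rho$ does obey a Leibniz rule, but it is too weak because of the obstruction of \cite{BR}. We use an intermediate functional, in which one may enlarge the base point $\rho$ by any positive operator at the price of its trace.

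\subsection*{Our contribution}
Theorem \ref{main} reduces the decoherence rate of \eqref{gen} to a static inequality between local quantities. The constants are uniform in the size of the system, and no smallness of $H$ or $\gamma$ is assumed. We deduce logarithmic decoherence times for degenerate or sparse noise (Theorem \ref{prim}), a comparison of any dephased Hamiltonian dynamics with a classical Markov chain (Theorem \ref{deph}), and the diffusive law for systems conserving the magnetization (Corollary \ref{diff}).

\subsection*{Layout of the paper}
Section \ref{s2} fixes the setting and states the results. Section \ref{s3} introduces the truncated BKM functional, and Section \ref{s4} proves the main theorem. Decoherence times are estimated in Section \ref{s5}, and Section \ref{s6} treats examples.

\section{Preliminaries and statement of the main results}\label{s2}

\subsection{Local quantum Markov semigroups and decoherence}

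Let $\Lambda$ be a graph with $n$ vertices and degree at most $\Delta$, with balls $B(x,r)$. Each vertex carries a copy of $\mathbb C^d$. We consider the generator \eqref{gen}, with $\gamma>0$, under the following assumptions.
\begin{itemize}
\item $H=\sum_x h_x$, where $h_x$ is self-adjoint, supported in $B(x,r)$, and $\|h_x\|\le J$.
\item Each $L_a$ is self-adjoint, supported in a ball $B(x_a,r)$, and $\|L_a\|\le1$. At most $J$ indices $a$ are attached to any site. Some sites may carry no noise.
\end{itemize}
We work in the Schr\"odinger picture and write $\rho_t=\cP_t(\rho)$. All operators and maps are extended by the identity to a finite-dimensional reference system $R$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are unnormalized Schatten norms, $S$ is the von Neumann entropy and $D$ is the relative entropy.

Put $\partial=i[H,\cdot]$. The \emph{brackets of order $k$} are the self-adjoint operators
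\[
K_{a,k}=\partial^k(L_a),\qquad k\ge0 .
\]
The operator $K_{a,k}$ is supported in $B(x_a,(2k+1)r)$, and its norm is bounded in terms of $k,\Delta,r,J$. The decoherence-free algebra $\cN$ is the commutant of all the brackets \cite{DFR}. Let $E$ be the trace-preserving conditional expectation onto $\cN$. This algebra is invariant under $\partial$ and commutes with the $L_a$. Hence $E\rho_t=\cP_t(E\rho)=e^{-itH}(E\rho)e^{itH}$, and
\begin{equation}\label{DS}
D(\rho_t\|E\rho_t)=S(E\rho)-S(\rho_t).
\end{equation}
As in \cite{BR}, the decoherence time is
\[
\deco(\varepsilon)=\inf\{t\ge0:\ \|\rho_t-E\rho_t\|_1\le\varepsilon\ \text{ for all states }\rho\text{ of the spins}\},\qquad 0<\varepsilon<1 .
\]
We denote by $\gap(\cL)$ the smallest value of $-\operatorname{Re}z$ over the eigenvalues $z$ of $\cL$ on $\ker E$.

\subsection{The local H\"ormander condition and entropy production}

\begin{definition}
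An operator is \emph{$(k,M)$-generated at $x$} if it is a linear combination, with coefficients of total modulus at most $M$, of products of at most $M$ brackets $K_{a,j}$ with $j\le k$ and $x_a\in B(x,M)$. The empty product is $\II$. The QMS satisfies the \emph{local H\"ormander condition} $\mathrm H(m,M)$ if, for every $a$, the bracket $K_{a,m+1}$ is $(m,M)$-generated at $x_a$.
\end{definition}

The condition asks the brackets to close up locally. It does not ask them to generate all observables, so conservation laws are allowed. For periodic interactions, it can be verified on a finite window.

Throughout, $C$ and $c$ denote positive constants that depend only on $\Delta,d,r,J,m,M$ and may change from line to line. They never depend on $\Lambda$, $\gamma$, $R$ or the state. We set
\[
\Gamma=1+\gamma,\qquad t_0=\Gamma^{-1},\qquad \kappa=2^{m+2}-2m-4,\qquad \gamma_*=\gamma\,\Gamma^{-\kappa}.
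\]
In particular $\gamma_*=\gamma/(1+\gamma)^2$ when $m=1$. For an operator $K$, let
\[
W_K(\rho)=\|[K,\sqrt\rho]\|_2^2 .
\]
Up to normalization this is the Wigner--Yanase skew information, that is, a local Dirichlet form of $\sqrt\rho$.

\begin{theorem}\label{main}
Assume $\mathrm H(m,M)$. For each $x$, let $\cG_x$ be a group of at most $M$ unitaries and $\cK_x$ a set of at most $M$ operators, all $(m,M)$-generated at $x$. Define
\[
E_x(\rho)=\frac1{|\cG_x|}\sum_{u\in\cG_x}u\rho u^*,\qquad
\cI(\rho)=\sum_x D(\rho\|E_x\rho)+\sum_x\sum_{K\in\cK_x}W_K(\rho).
\]
Then, for every reference system and every joint state $\rho$,
\begin{equation}\label{maineq}
\int_{t_0/2}^{t_0}\cI(\rho_t)\,dt\le\frac C{\gamma_*}\big(S(\rho_{t_0})-S(\rho)\big).
\end{equation}
\end{theorem}

The conditional expectation onto the commutant of any local $*$-algebra is an average over a finite group: take the signed permutation matrices in each block. Thus \eqref{maineq} says that the degenerate dynamics produces entropy as fast as the reversible block dynamics associated with the brackets, up to a local constant.

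\begin{corollary}\label{decay}
In the setting of Theorem \ref{main}, let $c_0,c_1\ge1$.
\begin{enumerate}
\item[(i)] Fix $R$, possibly trivial. If $D(\rho\|E\rho)\le c_0\,\cI(\rho)$ for all states, then
\[
D(\rho_t\|E\rho_t)\le2e^{-c\gamma_*t/c_0}D(\rho\|E\rho),\qquad
\deco(\varepsilon)\le\frac{C c_0}{\gamma_*}\ln\frac{8n\ln d}{\varepsilon^2}.
\]
If the hypothesis holds for all $R$, the bound on $\deco$ holds in diamond norm.
\item[(ii)] If $\|X-EX\|_2^2\le c_1\sum_x\sum_{K\in\cK_x}\|[K,X]\|_2^2$ for all self-adjoint $X$, then
\[
\|\cP_t(X-EX)\|_2\le 2e^{-c\gamma_*t/c_1}\|X-EX\|_2\quad\text{for all }X .
\]
In particular $\gap(\cL)\ge c\gamma_*/c_1$.
\end{enumerate}
\end{corollary}

A prefactor larger than $1$ is unavoidable, since the initial entropy production can vanish. The relative entropies in $\cI$ are also needed: by \cite[Theorem 5.1]{BR}, the hypothesis of (i) fails with the terms $W_K$ alone whenever $\cN$ is non-trivial.

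\subsection{Application to decoherence rates}

In the applications the spins are qubits, with Pauli matrices $X_x,Y_x,Z_x$.

\begin{theorem}\label{prim}
Assume that $X_x$ and $Z_x$ are $(m,M)$-generated at $x$, for every $x$. Then the QMS is primitive and, for every joint state $\rho$ with marginal $\rho_R$,
\[
D(\rho_t\|2^{-n}\II\otimes\rho_R)\le2e^{-c\gamma_*t}\,D(\rho\|2^{-n}\II\otimes\rho_R).
\]
The decoherence time in diamond norm is at most $C\gamma_*^{-1}\ln(2n/\varepsilon)$.
\end{theorem}

We next consider \emph{dephasing}, that is, one Lindblad operator $Z_x$ at each site. Let $H$ be any non-diagonal Hamiltonian as above, with matrix elements $H_{ss'}$ in the basis $s\in\{0,1\}^\Lambda$. Its \emph{golden rule chain} jumps from $s$ to $s'$ at rate $|H_{ss'}|^2$ and has Dirichlet form
\[
\cE(f)=\frac12\sum_{s,s'}|H_{ss'}|^2\,|f(s)-f(s')|^2 .
\]
Let $\bar f$ be the function obtained by averaging $f$ over each connected component of this chain. Let $\lcl$ and $\cls$ be the best constants in
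\[
\lcl\sum_s|f(s)-\bar f(s)|^2\le\cE(f),\qquad
\sum_s p(s)\ln\frac{p(s)}{\bar p(s)}\le\cls\,\cE(\sqrt p)\quad(p\ge0).
\]

\begin{theorem}\label{deph}
Under dephasing, $\mathrm H(1,M)$ holds with $M$ depending only on $\Delta,r,J$. The algebra $\cN$ consists of the diagonal operators that are constant on the components of the golden rule chain. Moreover, for every $\gamma>0$:
\begin{enumerate}
\item[(i)] every state of the spins satisfies
\[
D(\rho_t\|E\rho_t)\le2\exp\Big(-\frac{c\,\gamma\,t}{(1+\gamma)^2(1+\cls)}\Big)D(\rho\|E\rho);
\]
\item[(ii)] $\gap(\cL)\ge c\,\gamma(1+\gamma)^{-2}\min\{1,\lcl\}$;
\item[(iii)] if $H$ is real and $\lcl\le\gamma^2/2$, then $\gap(\cL)\le2\lcl/\gamma$ and $\deco(\varepsilon)\ge\frac{\gamma}{2\lcl}\ln\frac1\varepsilon$.
\end{enumerate}
\end{theorem}

The golden rule chain is usually derived in the limit $\gamma\to\infty$. The theorem shows that it governs slow relaxation at every fixed $\gamma$, however large the system is.

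\begin{corollary}\label{diff}
Let $\Lambda=\{1,\dots,L\}^\nu\subset\mathbb Z^\nu$ with $L\ge2$, and consider dephasing. Assume that $H$ commutes with $\sum_xZ_x$, and that $|H_{ss'}|\ge1/J$ whenever $s'$ is obtained from $s$ by exchanging two opposite neighbouring spins. Then
\[
D(\rho_t\|E\rho_t)\le2\exp\Big(-\frac{c\,\gamma\,t}{(1+\gamma)^2L^2}\Big)D(\rho\|E\rho).
\]
If moreover $H$ is real and $\gamma L\ge C$, then
\[
\frac{c\,\gamma}{(1+\gamma)^2L^2}\le\gap(\cL)\le\frac C{\gamma L^2},\qquad
c\,\gamma L^2\ln\frac1\varepsilon\le\deco(\varepsilon)\le C\Big(\gamma+\frac1\gamma\Big)L^2\ln\frac L\varepsilon .
\]
\end{corollary}

The two bounds on the gap match in $L$ for every $\gamma$, and match in both parameters for $\gamma\ge1$. The hypotheses cover $H=\sum_{x\sim y}(X_xX_y+Y_xY_y)+V$, where $V$ is any diagonal interaction of finite range and bounded local strength. Neither integrability nor translation invariance is used.

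\section{The truncated BKM functional}\label{s3}

\subsection{The BKM norm}

For $\omega>0$ with eigenvalues $w_i$, the BKM norm of an operator $Y$ is given, in an eigenbasis of $\omega$, by
\[
\|Y\|_\omega^2=\sum_{i,j}\frac{|Y_{ij}|^2}{\ell(w_i,w_j)},\qquad \ell(v,w)=\frac{v-w}{\ln v-\ln w},\quad \ell(w,w)=w .
\]
It satisfies $\|Y^*\|_\omega=\|Y\|_\omega$ and $\|Y\|^2_{\lambda\omega}=\lambda^{-1}\|Y\|_\omega^2$. It is also monotone: $\|\Phi(Y)\|_{\Phi(\omega)}\le\|Y\|_\omega$ for every channel $\Phi$ with $\Phi(\omega)>0$ \cite{Lieb,Petz}. We use the following form of this property. If $\Phi$ is completely positive and trace non-increasing, and $\omega,\omega'>0$, then
\begin{equation}\label{mono}
\Phi(\omega)\le\omega'\quad\Longrightarrow\quad\|\Phi(Y)\|_{\omega'}\le\|Y\|_\omega .
\end{equation}
To see this, apply the channel $X\oplus X'\mapsto(\Phi(X)+X')\oplus(\Tr X-\Tr\Phi(X))$ to $Y\oplus0$ at the base point $\omega\oplus(\omega'-\Phi(\omega))$. Singular cases follow by replacing $\Phi$ with $(1-\varepsilon)\Phi$.

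In particular, $\|Y\|_\omega$ decreases with $\omega$. Applying \eqref{mono} to $X\oplus X'\mapsto X+X'$ and to $z\mapsto z\nu/\Tr\nu$ gives
\begin{equation}\label{sub}
\|Y_1+Y_2\|^2_{\omega_1+\omega_2}\le\|Y_1\|_{\omega_1}^2+\|Y_2\|_{\omega_2}^2,\qquad
\|\nu\|_\omega^2\le\Tr\nu\quad(0\le\nu\le\omega).
\end{equation}
Finally, as in \cite{GR}, Taylor's formula gives
\begin{equation}\label{chi}
D(\rho\|\omega)-\Tr\r\rho+\Tr\omega=\int_0^1(1-s)\|\rho-\omega\|^2_{(1-s)\omega+s\rho}\,ds\le\|\rho-\omega\|_\omega^2 .
\end{equation}

\subsection{Truncation and the Leibniz rule}

\begin{definition}
For $\rho>0$ and any operator $Y$, set
\[
\hh(Y|\rho)=\inf_{\nu\ge0}\big\{\|Y\|_{\rho+\nu}^2+\Tr\nu\big\}.
\]
\end{definition}

For scalars this is Huber's function, equal to $|y|^2/\rho$ if $|y|\le\rho$ and to $2|y|-\rho$ otherwise. For matrices it retains the logarithmic cost of small rotations, which $W_K$ does not see.

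\begin{proposition}\label{prop}
Let $\rho>0$.
\begin{enumerate}
\item[(i)] The map $Y\mapsto\hh(Y|\rho)$ is convex. Moreover, $\hh(Y^*|\rho)=\hh(Y|\rho)\le\|Y\|_\rho^2$ and
\[
\hh(zY|\rho)\le\max\{|z|,|z|^2\}\,\hh(Y|\rho),\qquad z\in\mathbb C .
\]
\item[(ii)] $\hh(\Phi(Y)|\Phi(\rho))\le\hh(Y|\rho)$ for every unital channel $\Phi$.
\item[(iii)] $W_K(\rho)\le(\frac14+16\|K\|^2)\,\hh([K,\rho]\,|\rho)$ for every operator $K$.
\item[(iv)] If $\|A\|\le1$, then $\hh(AY|\rho)$ and $\hh(YA|\rho)$ are at most $32\,\hh(Y|\rho)+4W_A(\rho)$.
\item[(v)] If $E'$ is the average over a finite group $\cG$ of unitaries, then $D(\rho\|E'\rho)\le2|\cG|\,\hh(\rho-E'\rho\,|\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{sub} and homogeneity, $\|Y\|^2_{\rho+\nu}$ is jointly convex in $(Y,\nu)$, so its partial infimum is convex. For $|z|\ge1$, use the same $\nu$ for $Y$ and $zY$. For $|z|\le1$, use convexity, phase invariance and $\hh(0|\rho)=0$. The other claims are immediate.

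(ii) Given a competitor $\nu$ for $\hh(Y|\rho)$, use $\Phi(\nu)$.

(iii) Let $\nu\ge0$ and $\omega=\rho+\nu$. In an eigenbasis of $\omega$, define the norm
\[
N(Y)^2=\sum_{i,j}\frac{|Y_{ij}|^2}{(\sqrt{w_i}+\sqrt{w_j})^2}.
\]
Then $N([K,\omega])=\|[K,\sqrt\omega]\|_2$. Since $\ell(v,w)\le(\sqrt v+\sqrt w)^2/4$, we have $N(Y)\le\frac12\|Y\|_\omega$. As $\nu\le\omega$,
\[
N(K\nu)^2\le\Tr(K\nu\omega^{-1}\nu K^*)\le\|K\|^2\Tr\nu ,
\]
and the same bound holds for $N(\nu K)^2$. Therefore
\[
\|[K,\sqrt\omega]\|_2\le\tfrac12\|[K,\rho]\|_\omega+2\|K\|\sqrt{\Tr\nu}.
\]
The Powers--St{\o}rmer inequality \cite{PS} gives $\|\sqrt\omega-\sqrt\rho\|_2^2\le\Tr\nu$, whence
\[
\|[K,\sqrt\rho]\|_2\le\tfrac12\|[K,\rho]\|_\omega+4\|K\|\sqrt{\Tr\nu}.
\]
Apply the Cauchy--Schwarz inequality and minimize over $\nu$.

(iv) Let $\|V\|\le1$ and $Q=[V,\sqrt\rho]$. From $V\sqrt\rho=\sqrt\rho\,V+Q$ we get $V\rho V^*\le2\rho+2QQ^*$. For $\nu\ge0$, it follows that
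\[
V(\rho+\nu)V^*\le2(\rho+\nu'),\qquad \nu'=QQ^*+\tfrac12V\nu V^* .
\]
By \eqref{mono}, $\|VYV^*\|^2_{\rho+\nu'}\le2\|Y\|^2_{\rho+\nu}$. Also $\Tr\nu'\le W_V(\rho)+\frac12\Tr\nu$. Hence
\[
\hh(VYV^*|\rho)\le2\,\hh(Y|\rho)+W_V(\rho).
\]
Now take $V_z=(\II+zA)/2$ for $z\in\{\pm1,\pm i\}$. Then $AY=\sum_z\bar z\,V_zYV_z^*$ and $W_{V_z}=W_A/4$. By (i), $\hh(AY|\rho)\le4\sum_z\hh(V_zYV_z^*|\rho)$, which gives the first bound. The second follows by taking adjoints.

(v) Let $\nu\ge0$ and $\omega=E'(\rho+\nu)$, so that $\omega\ge(\rho+\nu)/|\cG|$. We have $D(\rho\|\omega)=D(\rho\|E'\rho)+D(E'\rho\|\omega)$, and the last term is at least $\Tr\rho-\Tr\omega$ by Klein's inequality. Using \eqref{chi} and then \eqref{sub},
\[
D(\rho\|E'\rho)\le\|\rho-\omega\|_\omega^2\le2\|\rho-E'\rho\|_\omega^2+2\|E'\nu\|_\omega^2\le2|\cG|\,\|\rho-E'\rho\|^2_{\rho+\nu}+2\Tr\nu .
\]
Minimize over $\nu$.
\end{proof}

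\section{Entropy production and the bracket condition}\label{s4}

By continuity, it suffices to prove Theorem \ref{main} for $\rho>0$. Since $\cP_t$ is unital, $\rho_t$ is then bounded below uniformly in $t$. Define
\[
F_k(\rho)=\sum_a\sum_{j\le k}\hh([K_{a,j},\rho]\,|\rho),\qquad 0\le k\le m+1 .
\]
Each $F_k(\rho_t)$ is bounded and upper semicontinuous in $t$. Computing in an eigenbasis of $\rho_t$ gives
\begin{equation}\label{EP}
\frac d{dt}S(\rho_t)=\frac\gamma2\sum_a\|[L_a,\rho_t]\|_{\rho_t}^2\ge\frac\gamma2F_0(\rho_t).
\end{equation}
We shall bound $\cI$ by $F_m$, and the time integral of $F_m$ by that of $F_0$.

\subsection{Local maps and their commutators}

Say that a linear map $T$ has \emph{level $k$ at $x$} if it is a linear combination, with coefficients of total modulus at most $C$, of maps
\begin{equation}\label{elem}
X\longmapsto A\,[K,X]\,B .
\end{equation}
Here $K$ is a bracket, $A$ and $B$ are products of at most $C$ brackets, and all the brackets $K_{b,j}$ involved satisfy $j\le k$ and $x_b\in B(x,C)$. Write $\ad_K=[K,\cdot]$. If $K$ is $(k,C)$-generated at $x$, then $\ad_K$ has level $k$ at $x$, by the Leibniz rule for commutators.

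\begin{lemma}\label{local}
Let $(T_\alpha)$ be a family of maps, each of level $k\le m+1$ at some site, with at most $C$ maps per site. Then $\sum_\alpha\hh(T_\alpha\rho\,|\rho)\le CF_k(\rho)$.
\end{lemma}

\begin{proof}
Parts (i), (iii) and (iv) of Proposition \ref{prop} show that, for a bracket $K'$ of order at most $m+1$,
\[
\hh(K'Y|\rho)+\hh(YK'|\rho)\le C\,\hh(Y|\rho)+C\,\hh([K',\rho]\,|\rho).
\]
Removing the factors of $A$ and $B$ one at a time, we bound $\hh(A[K,\rho]B\,|\rho)$ by $C$ times the sum of the terms of $F_k(\rho)$ located near $x$. By part (i), this bound extends to the linear combinations allowed above. Since the degree is bounded, each term of $F_k(\rho)$ is used for at most $C$ indices $\alpha$.
\end{proof}

Two consequences are
\begin{equation}\label{close}
F_{m+1}\le CF_m,\qquad \cI\le CF_m .
\end{equation}
The first holds because $\ad_{K_{a,m+1}}$ has level $m$ at $x_a$, by $\mathrm H(m,M)$. For the second, note that $\rho-E_x\rho=-|\cG_x|^{-1}\sum_u[u,\rho]u^*$. Thus $\mathrm{id}-E_x$ has level $m$ at $x$, and so does $\ad_K$ for $K\in\cK_x$. Now use Proposition \ref{prop}(v) and (iii).

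Write $\cL=-i\ad_H+\gamma\cD$, where $\cD=-\frac12\sum_b\ad_{L_b}^2$. For a linear map $T$, put $T'=T\cL-\cL T$.

\begin{lemma}\label{comm}
Let $k\le m-1$ and $T=\ad_{K_{a,k}}$. Then
\[
T'=\ad_{K_{a,k+1}}+\gamma U_1,\qquad T''=\ad_{K_{a,k+2}}+\gamma U_2+\gamma^2U_3,
\]
where $U_1$ and $U_3$ have level $k$, and $U_2$ has level $k+1$, at $x_a$.
\end{lemma}

\begin{proof}
The commutator of the map \eqref{elem} with $-i\ad_H$ is
\[
X\longmapsto(\partial A)[K,X]B+A[\partial K,X]B+A[K,X](\partial B).
\]
Hence this operation raises the level by one, and it sends $\ad_K$ to $\ad_{\partial K}$. In the commutator of \eqref{elem} with $\cD$, only the boundedly many $L_b$ whose supports meet those of $A$, $K$ or $B$ contribute. Composing \eqref{elem} with $\ad_{L_b}^2$, on either side, gives a combination of maps of the same form and the same level. So this operation preserves the level. Applying these two observations twice proves the lemma.
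\end{proof}

\subsection{An interpolation inequality along the semigroup}

For $0\le u\le1$, set
\[
\varphi_k(u)=\int_{ut_0}^{t_0}F_k(\rho_t)\,dt .
\]

\begin{proposition}\label{interp}
For $0\le k\le m-1$ and $0<\theta\le u\le1$,
\[
\varphi_{k+1}(u)\le C\,\Gamma^2\theta^{-2}\varphi_k(u-\theta)+C\,\theta\,\varphi_{k+2}(u-\theta).
\]
\end{proposition}

\begin{proof}
Let $\eta=\theta t_0$, $t\in[ut_0,t_0]$ and $T=\ad_{K_{a,k}}$. The curve $g(s)=\cP_{t-s}T\rho_s$ has derivatives $g'(s)=\cP_{t-s}T'\rho_s$ and $g''(s)=\cP_{t-s}T''\rho_s$. Denote by $\langle\cdot\rangle$ the uniform average over $s\in[t-\eta,t]$, and let $w(s)=(s-t+\eta)/\eta\in[0,1]$. Taylor's formula reads
\[
g'(t)=\eta^{-1}\big(g(t)-g(t-\eta)\big)+\langle\eta\,w\,g''\rangle .
\]
By Lemma \ref{comm}, this becomes
\begin{align*}
[K_{a,k+1},\rho_t]={}&\eta^{-1}T\rho_t-\eta^{-1}\cP_\eta T\rho_{t-\eta}-\gamma U_1\rho_t+\eta\gamma^2\langle w\,\cP_{t-s}U_3\rho_s\rangle\\
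&+\eta\,\langle w\,\cP_{t-s}[K_{a,k+2},\rho_s]\rangle+\eta\gamma\,\langle w\,\cP_{t-s}U_2\rho_s\rangle .
\end{align*}
The four terms on the first line involve maps of level $k$, with coefficients at most $\Gamma/\theta$. The two terms on the second line involve maps of level at most $k+2$, with coefficients at most $\theta\le1$.

Apply $\hh(\cdot|\rho_t)$. We use Proposition \ref{prop}(i) for the sum, the coefficients and the averages. We use Proposition \ref{prop}(ii) in the form $\hh(\cP_{t-s}Y|\rho_t)\le\hh(Y|\rho_s)$. Summing over $a$ with Lemma \ref{local}, and adding $F_k(\rho_t)$ to both sides, we obtain
\[
F_{k+1}(\rho_t)\le C\Gamma^2\theta^{-2}\big(F_k(\rho_t)+F_k(\rho_{t-\eta})+\langle F_k(\rho_s)\rangle\big)+C\theta\,\langle F_{k+2}(\rho_s)\rangle .
\]
Integrate over $t\in[ut_0,t_0]$. All the times that occur on the right lie in $[(u-\theta)t_0,t_0]$, and the claim follows.
\end{proof}

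\subsection{Proof of Theorem \ref{main}}

The error term in Proposition \ref{interp} is evaluated at earlier times. We absorb it with weights that vanish at $t=0$, a device familiar from \cite{Her,Vil}. For $0\le k\le m+1$, put
\[
p_k=2^{m+1}-2^{m+1-k},\qquad \Phi_k=\sup_{0<u\le1}u^{p_k}\varphi_k(u)<\infty .
\]
Fix $k\le m-1$ and let $b=2^{m-k-1}\ge1$. Then $p_{k+1}-2b=p_k$ and $p_{k+1}+b=p_{k+2}$. For $0<\varepsilon\le1/2$, apply Proposition \ref{interp} with $\theta=\varepsilon u^b\le u/2$. This gives
\[
u^{p_{k+1}}\varphi_{k+1}(u)\le C\Gamma^2\varepsilon^{-2}u^{p_k}\varphi_k(u/2)+C\varepsilon\,u^{p_{k+2}}\varphi_{k+2}(u/2),
\]
and therefore
\begin{equation}\label{rec}
\Phi_{k+1}\le C\Gamma^2\varepsilon^{-2}\Phi_k+C\varepsilon\,\Phi_{k+2}.
\end{equation}

We claim that $\Phi_{k+1}\le C\Gamma^{e_k}\Phi_k$ for $0\le k\le m$, where $e_k=2^{m-k+1}-2$. For $k=m$, this follows from \eqref{close} and $p_{m+1}\ge p_m$. Suppose it holds for $k+1$. In \eqref{rec}, choose $\varepsilon=c\,\Gamma^{-e_{k+1}}$ with $c$ so small that the last term is at most $\Phi_{k+1}/2$. We get the claim for $k$, because $e_k=2+2e_{k+1}$.

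Since $\sum_{k=0}^{m-1}e_k=\kappa$ and $p_0=0$, we conclude from \eqref{close} and \eqref{EP} that
\[
\int_{t_0/2}^{t_0}\cI(\rho_t)\,dt\le C\varphi_m(1/2)\le C\,\Gamma^\kappa\Phi_0\le\frac{C\,\Gamma^\kappa}{\gamma}\big(S(\rho_{t_0})-S(\rho)\big).
\]
This is \eqref{maineq}.\qed

\section{Application to decoherence times}\label{s5}

\subsection{From entropy production to decay}

\begin{proof}[Proof of Corollary \ref{decay}]
(i) Let $D_t=D(\rho_t\|E\rho_t)$. By \eqref{DS}, it is non-increasing and $D_0-D_{t_0}=S(\rho_{t_0})-S(\rho)$. Theorem \ref{main} gives
\[
\frac{t_0}2D_{t_0}\le\frac{Cc_0}{\gamma_*}(D_0-D_{t_0}).
\]
Thus $(1+\beta t_0)D_{t_0}\le D_0$ with $\beta=c\gamma_*/c_0$, and we may assume $\beta t_0\le1$. Iterating,
\[
D_t\le e^{-\beta(t-t_0)/2}D_0\le2e^{-\beta t/2}D_0 .
\]
For any $R$, we have $D_0\le D(\rho\|d^{-n}\II\otimes\rho_R)\le2n\ln d$. Pinsker's inequality now gives the bound on $\deco$.

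(ii) Let $X$ be self-adjoint with $EX=0$, and put $X_t=\cP_t(X)$ and $q=d^n$. For $\rho=(\II+\varepsilon X)/q$,
\[
W_K(\rho_t)=\frac{\varepsilon^2}{4q}\|[K,X_t]\|_2^2+O(\varepsilon^3),\qquad
S(\rho_t)=\ln q-\frac{\varepsilon^2}{2q}\|X_t\|_2^2+O(\varepsilon^3).
\]
Drop the relative entropies from \eqref{maineq}, divide by $\varepsilon^2$ and let $\varepsilon\to0$. Since $\|X_t\|_2$ is non-increasing, the hypothesis yields
\[
\frac{t_0}2\|X_{t_0}\|_2^2\le\frac{Cc_1}{\gamma_*}\big(\|X\|_2^2-\|X_{t_0}\|_2^2\big).
\]
Iterate as in (i). A general $X$ is treated by splitting it into real and imaginary parts.
\end{proof}

We shall use the following consequence of data processing. If the $E_x$ commute with each other, then
\begin{equation}\label{han}
D\Big(\rho\,\Big\|\prod_xE_x\,\rho\Big)\le\sum_xD(\rho\|E_x\rho).
\end{equation}
Indeed, for two commuting trace-preserving conditional expectations,
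\[
D(\rho\|E_1E_2\rho)=D(\rho\|E_1\rho)+D(E_1\rho\|E_1E_2\rho)\le D(\rho\|E_1\rho)+D(\rho\|E_2\rho),
\]
and one concludes by induction.

\begin{proof}[Proof of Theorem \ref{prim}]
The bracket $K_{a,m+1}$ is a bounded combination of Pauli strings in a ball of bounded radius. Hence $\mathrm H(m,M')$ holds for some $M'\le C$, and $\cN=\mathbb C\II$. Let $\cG_x$ be the group generated by $X_x$ and $Z_x$. Then $E_x$ replaces the qubit $x$ by the maximally mixed state, and $\prod_xE_x=E$. By \eqref{han}, Corollary \ref{decay}(i) applies with $c_0=1$ for every $R$.
\end{proof}

\subsection{Comparison with the golden rule chain}

\begin{proof}[Proof of Theorem \ref{deph}, except part (iii)]
For $A\subset\Lambda$, let $s^A$ be the configuration $s$ with the spins of $A$ flipped, and put
\[
H_A=\sum_s H_{s^As}\,\ket{s^A}\bra s,\qquad H=\sum_AH_A .
\]
If $A\ne\emptyset$ and $H_A\ne0$, then $A$ lies in a ball of radius $r$. In that case $H_A$ is self-adjoint, is supported within distance $2r$ of $A$, and has norm at most $C$. The diagonal part $H_\emptyset$ is the sum of the diagonal parts of the $h_x$.

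\emph{The H\"ormander condition.} Every diagonal operator of bounded norm, supported near $x$, is $(0,C)$-generated at $x$. Next, $\partial Z_x=2i\sum_{A\ni x}H_AZ_x$. Let $Z_T=\prod_{y\in T}Z_y$, so that $Z_TH_AZ_T=(-1)^{|A\cap T|}H_A$. With $B=B(x,2r)$ and $x\in A\subset B$, it follows that
\[
2iH_A=2^{-|B|}\sum_{T\subset B}(-1)^{|A\cap T|}\,Z_T(\partial Z_x)Z_xZ_T .
\]
Hence $H_A$ is $(1,C)$-generated at each $x\in A$. The operator $\partial^2Z_x=i[H,\partial Z_x]$ involves only boundedly many of the $H_A$, $A\neq\emptyset$, and of the diagonal parts of the $h_y$, all located near $x$. It is therefore $(1,C)$-generated at $x$.

An operator commutes with all the $Z_x$ and $\partial Z_x$ exactly when it is a diagonal function $f$ with $f(s)=f(s')$ whenever $H_{ss'}\ne0$. Such an $f$ commutes with $H$, and so with all the brackets. This identifies $\cN$.

\emph{The static inequalities.} Take $\cG_x=\{\II,Z_x\}$. Let $\cK_x$ consist of $Z_x$ and of the operators $H_A$ and $|H_A|$ with $A\ni x$ and $H_A\neq 0$. The operator $|H_A|$ is local and diagonal, with entries $|H_{s^As}|$, so this choice is admissible.

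Let $p(s)=\bra s\rho\ket s$ and $\xi=\sqrt\rho$, so that $\|\xi\ket s\|=\sqrt{p(s)}$. We have
\[
\|\xi H_A\ket s\|=|H_{s^As}|\sqrt{p(s^A)},\qquad
\big\|\xi|H_A|\ket s\big\|=|H_{s^As}|\sqrt{p(s)},\qquad
\|H_A\xi\ket s\|=\big\||H_A|\xi\ket s\big\| .
\]
The triangle inequality therefore gives
\[
|H_{s^As}|\,\big|\sqrt{p(s^A)}-\sqrt{p(s)}\big|\le\|[H_A,\xi]\ket s\|+\big\|[|H_A|,\xi]\ket s\big\| .
\]
Squaring and summing over $s$ and $A$,
\begin{equation}\label{cl}
\cE(\sqrt p)\le\sum_{A\ne\emptyset}\big(W_{H_A}(\rho)+W_{|H_A|}(\rho)\big).
\end{equation}
Identify $p$ with the diagonal state $\prod_xE_x\rho$. Then $E\rho=\bar p$, and \eqref{han} and \eqref{cl} imply
\[
D(\rho\|E\rho)=D(\rho\|p)+D(p\|\bar p)\le(1+\cls)\,\cI(\rho).
\]
Part (i) now follows from Corollary \ref{decay}(i), with $m=1$.

For (ii), let $X$ be self-adjoint with diagonal $f$. Expanding \eqref{cl} to second order around the maximally mixed state gives
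\[
\cE(f)\le\sum_{A\neq\emptyset}\big(\|[H_A,X]\|_2^2+\|[|H_A|,X]\|_2^2\big).
\]
Moreover,
\[
\|X-EX\|_2^2=\|X-f\|_2^2+\|f-\bar f\|_2^2\le\frac14\sum_x\|[Z_x,X]\|_2^2+\frac{\cE(f)}{\lcl}.
\]
Hence Corollary \ref{decay}(ii) applies with $c_1=\max\{1,1/\lcl\}$.
\end{proof}

\subsection{Existence of a slow mode}

Since $\cL$ is not normal, a slowly varying test function does not by itself bound the gap from above. We construct an eigenvector by a Schur complement, which is an exact form of the strong-noise expansion used in \cite{CB,Zni}.

\begin{proof}[Proof of Theorem \ref{deph}(iii)]
Split the Hilbert--Schmidt space into diagonal and off-diagonal operators, and let $\Pi$ be the projection onto the latter. In this decomposition,
\[
\cL=\begin{pmatrix}0&-\mathsf B^*\\ \mathsf B&-\mathsf A\end{pmatrix},\qquad
\mathsf Bf=-i[H,f],\qquad \mathsf A=-\gamma\cD+i\,\Pi\ad_H\Pi .
\]
We have $\|\mathsf Bf\|_2^2=2\cE(f)$. The operator $\ket s\bra{s'}$ is an eigenvector of $-\cD$ whose eigenvalue is twice the Hamming distance between $s$ and $s'$. Thus $\operatorname{Re}\mathsf A\ge2\gamma$. For $0\le\mu\le\gamma$, it follows that $\|(\mathsf A-\mu)^{-1}\|\le1/\gamma$, and we define
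\[
\mathsf M(\mu)=\mathsf B^*(\mathsf A-\mu)^{-1}\mathsf B\qquad\text{on}\quad V=\{f:\bar f=0\}=(\ker\mathsf B)^\perp .
\]

The transposition $\Theta$ is a self-adjoint unitary of the Hilbert--Schmidt space. It commutes with $\cD$ and $\Pi$. Since $H$ is real, it anticommutes with $\ad_H$. Hence $\Theta\mathsf A\Theta=\mathsf A^*$ and $\Theta\mathsf B=-\mathsf B$, so $\mathsf M(\mu)$ is self-adjoint. It is positive definite because $\operatorname{Re}(\mathsf A-\mu)>0$. Its smallest eigenvalue $e(\mu)$ is continuous in $\mu$ and satisfies
\[
0<e(\mu)\le2\lcl/\gamma\le\gamma .
\]
By the intermediate value theorem, $e(\mu)=\mu$ for some $\mu\in(0,2\lcl/\gamma]$.

Let $f\ne0$ satisfy $\mathsf M(\mu)f=\mu f$, and put $X=f+(\mathsf A-\mu)^{-1}\mathsf Bf$. Then $\cL X=-\mu X$ and $EX=\bar f=0$, so $\gap(\cL)\le\mu$. Passing to the real or imaginary part, we may assume that $X$ is self-adjoint with $\|X\|_1=1$. Its spectral decomposition is a convex combination of states with signs. Therefore
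\[
\sup_\rho\|\rho_t-E\rho_t\|_1\ge\|\cP_t(X-EX)\|_1=e^{-\mu t},
\]
which gives the lower bound on $\deco$.
\end{proof}

\section{Illustration on three classes of spin systems}\label{s6}

\subsection{Conserved magnetization}

We use Yau's logarithmic Sobolev inequality for the simple exclusion process \cite{Yau}. There is a constant $C_\nu$ with the following property. On the box $\{1,\dots,L\}^\nu$, for every particle number and every function $p\ge0$ on the configurations with that particle number,
\begin{equation}\label{yau}
\sum_sp(s)\ln\frac{p(s)}{\bar p}\le C_\nu L^2\sum_s\sum_{x\sim y}\big(\sqrt{p(s^{xy})}-\sqrt{p(s)}\big)^2 .
\end{equation}
Here $\bar p$ is the mean of $p$, and $s^{xy}$ is $s$ with the spins at $x$ and $y$ exchanged.

\begin{proof}[Proof of Corollary \ref{diff}]
The components of the golden rule chain are the sectors of fixed particle number, and its Dirichlet form dominates $c$ times that of the exclusion process. By \eqref{yau}, $\cls\le CL^2$. Linearizing the logarithmic Sobolev inequality gives $\lcl\ge2/\cls\ge cL^{-2}$.

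Conversely, let $f$ vanish outside the one-particle sector and equal $x_1-(L+1)/2$ when the particle is at $x$. Then $\bar f=0$ and $\sum_s|f(s)|^2=L^\nu(L^2-1)/12$. The jumps have bounded range and bounded rates, so $\cE(f)\le CL^\nu$. Thus $\lcl\le CL^{-2}$, which is at most $\gamma^2/2$ when $\gamma L\ge C$. All the claims now follow from Theorem \ref{deph} and Pinsker's inequality.
\end{proof}

\subsection{Dephasing with a transverse field}

Suppose that $|H_{ss'}|\ge1/J$ whenever $s$ and $s'$ differ at exactly one site. Then $H_{\{x\}}=X_xg_x$, where $g_x$ is diagonal and local, with $\|g_x^{-1}\|\le J$. So $X_x=H_{\{x\}}g_x^{-1}$ is $(1,C)$-generated at $x$, and Theorem \ref{prim} applies. For instance, the transverse-field Ising model on any graph of bounded degree decoheres under pure dephasing in time
\[
O\big((\gamma+\gamma^{-1})\ln(2n/\varepsilon)\big)
\]
in diamond norm. The interaction may be arbitrarily strong compared with the noise, and it only affects the constant.

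\subsection{Noise on a sparse set of sites}

Let
\[
H=\sum_{x\sim y}\big(a_{xy}X_xX_y+b_{xy}Y_xY_y+c_{xy}Z_xZ_y\big)+\text{(bounded on-site fields)},
\]
with bounded couplings and $|a_{xy}|,|b_{xy}|\ge1/J$. Let the Lindblad operators be $X_x,Y_x,Z_x$ for $x$ in a subset $S_0\subset\Lambda$. Following the infection rule of quantum control theory \cite{BBBG}, obtain $S_{k+1}$ from $S_k$ by adding every site that is the only neighbour outside $S_k$ of some site of $S_k$.

\begin{proposition}
If $S_m=\Lambda$, then the conclusions of Theorem \ref{prim} hold, with constants depending on $m$ but not on $n$.
\end{proposition}

\begin{proof}
We show by induction that the Pauli matrices at each site of $S_k$ are $(k,C)$-generated at that site. Let $y$ be the only neighbour of $x\in S_k$ outside $S_k$. Then
\[
\partial Z_x=V+V',\qquad V=2a_{xy}Y_xX_y-2b_{xy}X_xY_y,
\]
where $V'$ is bounded and supported in $S_k\cap B(x,1)$. The operator $\partial Z_x$ is $(k+1,C)$-generated by the Leibniz rule, and hence so is $V$. Finally, $Y_xV+VY_x=4a_{xy}X_y$ and $X_xV+VX_x=-4b_{xy}Y_y$.
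\end{proof}

For example, consider a chain in which every interval of some fixed length contains two adjacent noisy sites. Its relative entropy decays at a rate independent of its length, however small the density of noisy sites is.

\section{Conclusion and open questions}

Under the local H\"ormander condition, a Hamiltonian and a degenerate noise together produce entropy as efficiently as a reversible noise acting on the local algebras they generate. This brings such dynamics within reach of the entropy methods developed for non-primitive QMS, and it determines the order of the gap for dephased systems with a conserved magnetization.

Several questions are left open. Our bounds on the decoherence time in Corollary \ref{diff} differ by a factor $\ln L$, and we expect the upper bound to be the correct one. We have treated only self-adjoint Lindblad operators, for which the trace is invariant. Noise acting only at the boundary requires brackets of order growing with $L$, and is not covered. Finally, our results concern entropy and $\mathbb L_2$ decay. It would be interesting to know whether the same condition yields weak hypercontractivity in the amalgamated norms of \cite{BR}, with the constants of the reversible block dynamics.

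\end{document}
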